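\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Cr}{{\rm Cr}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
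\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{The plane Cremona group has the one percent property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be a probability measure on the group of birational transformations of the complex projective plane. We prove that if convolution by $\mu$ has norm at least $\eps$, then some coset of a virtually solvable subgroup has mass at least $\delta$, where $\delta>0$ depends only on $\eps$. No bound is assumed on the degrees of the transformations, on their number, or on their field of definition. We deduce the one percent property for the birational group of every complex projective surface.
\end{abstract}

\section{Introduction}

We write $\Cr$ for the group of birational transformations of $\PP^2_\C$, regarded as a discrete group. For a probability measure $\mu$ on a group $G$, we write $\|\mu\|$ for the norm of the operator $\lambda(\mu)=\sum_g\mu(g)\lambda(g)$, where $\lambda$ is the left regular representation. Our subject is the structure of the measures on $\Cr$ whose norm is not small.

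By Kesten's theorem \cite{Kesten}, a symmetric measure has norm one exactly when its support generates an amenable group. More generally, $\|\mu\|\ge\mu(gA)$ for every coset of an amenable subgroup $A$. The one percent problem asks for a converse.

\begin{definition}[\cite{BJ}]
A group $G$ has the {\em one percent property} if for every $\eps>0$ there is $\delta>0$ such that every probability measure on $G$ of norm at least $\eps$ gives mass at least $\delta$ to a coset of an amenable subgroup.
\end{definition}

For free groups, the problem goes back to Sert's thesis (see \cite{BJ}) and was posed again by Becker and Breuillard \cite{BB}, who treated measures on $\GL_d(\C)$ of norm close to one. In October 2026, Breuillard and Jacob\'e de Naurois \cite{BJ} proved the property for free and fully residually free groups, and conjectured it for hyperbolic groups and for $\GL_d(\C)$. They also showed that it fails for some Baumslag--Solitar groups, and so is not preserved by extensions.

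The Cremona group is neither hyperbolic nor linear; it even has finitely generated subgroups which are not linear \cite{Cornulier}. However, Cantat \cite{Cantat} and Urech \cite{Urech} proved that it satisfies the Tits alternative, which describes its symmetric measures of norm one. This leads to the following case of the problem, which lies outside the conjectures of \cite{BJ}.

\begin{question}\label{Q}
Does $\Cr$ have the one percent property?
\end{question}

There are two specific obstacles. The action of $\Cr$ on its infinite dimensional hyperbolic space is far from proper. Moreover, one of its parabolic subgroups is the de Jonqui\`eres group $\PGL_2(\C(x))\rtimes\PGL_2(\C)$, an extension for which no general permanence result is available. We show that the answer to Question \ref{Q} is nevertheless positive.

\medskip
\noindent{\bf Main Theorem.} {\it For every $\eps>0$ there is $\delta>0$ with the following property. If $\mu$ is a probability measure on $\Cr$ with $\|\mu\|\ge\eps$, then $\mu(gA)\ge\delta$ for some $g\in\Cr$ and some virtually solvable subgroup $A\subset\Cr$.}
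\medskip

\begin{remark}
Countable fields of characteristic zero embed in $\C$. So the theorem holds, with the same $\delta$, for birational maps and for polynomial automorphisms of the plane over any field of characteristic zero. We do not treat positive characteristic, and our proof gives no explicit value of $\delta$.
\end{remark}

One consequence is an inverse theorem for product sets in which the two factors may have unrelated sizes.

\begin{corollary}\label{cor:product}
For every $k\ge1$ there is $\delta>0$ such that, if $U,V\subset\Cr$ are finite and nonempty and $|UV|\le k|V|$, then a coset of a virtually solvable subgroup contains at least $\delta|U|$ elements of $U$.
\end{corollary}

Sections \ref{s:general} and \ref{s:notations} collect the background and notation. In section \ref{s:main} we derive the Main Theorem and its corollaries from five propositions, which are proved in section \ref{s:proofs}. Since $\Cr$ contains $\PGL_3(\C)$, the linear case is a prerequisite, and the first proposition supplies a proof of it. The other four deal with the two obstacles above.

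\section{General definitions}\label{s:general}

\subsection{Convolution norms}

Unless stated otherwise, measures are finitely supported probability measures and Hilbert spaces are real. We write $\check\mu$ for the image of $\mu$ under inversion. The following facts are standard.
\begin{itemize}
\item The norm is unchanged by translating $\mu$ or by enlarging the group, and $\|\check\mu*\mu\|=\|\mu\|^2$.
\item The norm does not decrease when $\mu$ is pushed forward by a homomorphism. It is unchanged if the kernel is amenable.
\end{itemize}
The passage to a level set of a matrix coefficient in the next lemma is taken from \cite{BJ}.

\begin{lemma}\label{lem:level}
If $\|\mu\|\ge\eps$, there are a finitely supported unit vector $u\ge0$ in $\ell^2(G)$ and a finite set $\Omega$ such that $\mu(\Omega)\ge\eps/16$ and $\langle\lambda(g)u,u\rangle\ge\eps/16$ for all $g\in\Omega$. In particular, every measure on $\Omega$ has norm at least $\eps/16$.
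\end{lemma}
\begin{proof}
Choose finitely supported unit vectors $u_1,u_2\ge0$ with $\langle\lambda(\mu)u_1,u_2\rangle\ge\eps/2$, and let $u$ be the normalization of $u_1+u_2$. The function $\langle\lambda(g)u,u\rangle$ is at most $1$ and has mean at least $\eps/8$.
\end{proof}

\begin{definition}
A group, or a family of groups, is {\em good} if it has the one percent property for finitely supported measures, with a single function $\delta(\eps)$.
\end{definition}

\begin{lemma}\label{lem:reduce}
Fix a good family. Suppose that for every $\eps>0$ there is $\delta>0$ such that every symmetric measure on $G$ of norm at least $\eps$ gives mass at least $\delta$ to a coset of a subgroup isomorphic to a member of the family. Then $G$ is good.
\end{lemma}
\begin{proof}
Given $\mu$ with $\|\mu\|\ge\eps$, let $\mu_1$ be $\mu$ conditioned on the set $\Omega$ of Lemma \ref{lem:level}. The hypothesis applies to $\check\mu_1*\mu_1$ and yields a coset of a subgroup $H$. By averaging, $\mu_1$ gives at least the same mass to some coset $gH$. Condition $\mu_1$ on $gH$ and translate it to $H$. The result has norm at least $\eps/16$, and $H$ belongs to the good family.
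\end{proof}

\subsection{Hyperbolic spaces}

A real hyperbolic space $\HH$, of any dimension, is a sheet of the hyperboloid $x\cdot x=1$ for a form of signature $(+,-,-,\ldots)$, with $\cosh d(x,y)=x\cdot y$. For $q,x\in\HH$, put
$$x^q=\frac{x}{q\cdot x}-q.$$
This is a tangent vector at $q$ of length less than one. We have
$|x^q-y^q|^2\le 2(x\cdot y)/((q\cdot x)(q\cdot y))$. Since the Gromov product of $x,y$ at $q$ differs from $d(q,[x,y])$ by a bounded amount, there is an absolute constant $C$ such that
\begin{equation}\label{eq:visual}
|x^q-y^q|\le Ce^{-d(q,[x,y])}.
\end{equation}

A unit tangent vector $\xi$ at $q$ determines a parametrized line. Let $t(x)$ be the coordinate of the projection of $x$ on this line. Then
$$f_{q,\xi}(x):=\tanh t(x)=\langle x^q,\xi\rangle=-\frac{\xi\cdot x}{q\cdot x}.$$
We say that this function is {\em based at} $q$, and we denote by $\cF$ the set of all the functions $f_{q,\xi}$.

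\subsection{Birational maps}

A subgroup of $\Cr$ is {\em bounded} if its elements have bounded degree. A {\em fibration} is a dominant rational map $\PP^2\dashrightarrow\PP^1$ with irreducible general fibre, considered up to automorphisms of $\PP^1$. We use the following known results.

\begin{enumerate}
\item[(C1)] The group $\Cr$ acts by isometries on the Picard--Manin lattice $\Z\ell\oplus\bigoplus_i\Z e_i$, whose basis is orthogonal with $\ell^2=1$ and $e_i^2=-1$. It therefore acts on a hyperbolic space, and a subgroup is bounded exactly when its orbits are bounded \cite{Cantat}. Let $W$ be the group generated by the permutations of the $e_i$ and the reflection in $\ell-e_1-e_2-e_3$. Then $\Cr\cdot\ell\subset W\ell$, and every $d\ell-\sum a_ie_i\in W\ell$ satisfies $d\ge1$, $a_i\ge0$ and $\sum a_i=3d-3$ \cite{BC}.

\item[(C2)] A finitely generated subgroup without loxodromic elements is bounded, or preserves a fibration whose fibres have genus $0$ or $1$ \cite{Cantat,Urech}. The stabilizer of a fibration of genus $0$ is conjugate to the de Jonqui\`eres group.

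\item[(C3)] The Zariski closure of a bounded subgroup is a linear algebraic group, and conjugation in $\Cr$ respects this structure \cite{BF}. By a theorem of Enriques, a connected algebraic subgroup is conjugate into $\PGL_3(\C)$ or into $\Aut^\circ(\mathbb F_n)$ for a Hirzebruch surface $\mathbb F_n$ (see \cite{Blanc}).

\item[(C4)] There is an integer $I$ such that every finite subgroup of $\Cr$ has a normal abelian subgroup of index at most $I$ generated by two elements \cite{Serre}. The same holds for the component group of an algebraic subgroup, since that is a quotient of a finite subgroup \cite{BS}.
\end{enumerate}

A group preserving two different fibrations is bounded, because the sum of their classes gives a fixed point in the hyperbolic space.

\section{Notations}\label{s:notations}

\subsection{Some subgroups of the Cremona group}

Let $K=\C(x)$ and $\cN=\PGL_2(K)$. The de Jonqui\`eres group is $\cJ=\cN\rtimes\PGL_2(\C)$, and we write $\bar g$ for the action of $g\in\cJ$ on $x$. We set
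\begin{align*}
\cB&=\cN\rtimes\{x\mapsto ax+b\}, & \cT&=\cN\rtimes\{x\mapsto x+b\},\\
\cP&=\PGL_2(\C[x])\rtimes\{x\mapsto ax+b\}, & \cD&=\cN\rtimes\{x\mapsto ax\}.
\end{align*}

We denote by $\fL$ the family of groups admitting a homomorphism to $\GL_8(\C)$ with amenable kernel. The stabilizer of a fibration of genus $1$ belongs to $\fL$, since it acts on the base with virtually abelian kernel.

For a finite symmetric subset $S\ni1$ of a group, we set
$$E_m(S)=\langle\, w[s,s']w^{-1}\ :\ s,s'\in S,\ w\in S^m\,\rangle,$$
and we call the displayed elements its {\em standard generators}. Note that $sE_m(S)s^{-1}\subset E_{m+1}(S)$ for $s\in S$.

\subsection{Large and negligible quantities}

Two of the proofs argue by contradiction with a sequence of measures. In these proofs all objects depend on an index, which we suppress. A quantity is {\em large} if it is bounded below by a positive constant, and {\em negligible} if it tends to zero. We pass to subsequences freely. The mass of a class of sets is negligible if the supremum of their masses is.

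\section{Main results}\label{s:main}

The propositions quoted in this section are stated in full and proved in section \ref{s:proofs}.

\begin{theorem}\label{thm:good}
The group $\Cr$ is good.
\end{theorem}
\begin{proof}
Let $\|\mu\|\ge\eps$. Let $\eta$ and $m_0$ be the absolute constants of Propositions \ref{prop:margulis} and \ref{prop:chain}.
\begin{enumerate}
\item There are a finite set $D$, of mass bounded below in terms of $\eps$, and a point $p$ in the convex hull of $\Cr\cdot\ell$, such that for $S=D^{-1}D$ the standard generators of $E_{m_0+1}(S)$ move $p$ by at most $\eta$ (Proposition \ref{prop:line}).
\item Hence $E_{m_0+1}(S)$ has no loxodromic element (Proposition \ref{prop:margulis}).
\item Hence $\langle S\rangle$ belongs to $\fL$ or is conjugate into $\cJ$ (Proposition \ref{prop:chain}).
\end{enumerate}
The set $D$ lies in a coset of $\langle S\rangle$. The family $\fL$ and the group $\cJ$ are good (Propositions \ref{prop:linear} and \ref{prop:jonq}), so Lemma \ref{lem:reduce} applies.
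\end{proof}

\begin{proof}[Proof of the Main Theorem]
Conditioning $\mu$ on a finite set of mass at least $1-\eps/2$ gives a measure of norm at least $\eps/2$. Apply Theorem \ref{thm:good} to it. The amenable subgroup may be taken finitely generated, and it is then virtually solvable by the Tits alternative \cite{Cantat}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
If $\mu$ is uniform on $U$, then $\langle\lambda(\mu)1_V,1_{UV}\rangle=|V|$, so $\|\mu\|\ge k^{-1/2}$.
\end{proof}

\begin{corollary}
The birational group of every complex projective surface has the one percent property.
\end{corollary}
\begin{proof}
By the same truncation, it is enough to show that the group is good. Rational surfaces are covered by Theorem \ref{thm:good}. For a surface ruled over a curve $Y$ of positive genus, $\PGL_2(\C(Y))\rtimes\Aut^\circ(Y)$ has finite index in the group, and we apply Lemmas \ref{lem:abelian} and \ref{lem:reduce}. In the remaining cases the group is the automorphism group of the minimal model. It acts on the N\'eron--Severi space with virtually abelian kernel, and we apply Proposition \ref{prop:linear}.
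\end{proof}

\section{Proofs of the five propositions}\label{s:proofs}

\subsection{The linear case}

The idea is to find a height which, at every vector, is increased by all but boundedly many of a given set of words. We need two preliminary lemmas.

\begin{lemma}\label{lem:ramsey}
Given $c>0$ and integers $k,N$, there is $M$ with the following property. Let $U_1,\ldots,U_M$ be orthogonal operators and $u$ a unit vector with $\langle U_iu,u\rangle\ge c$ for all $i$. Then there is a set of $N$ indices such that
$$\langle U_{i_1}^{-1}U_{i_2}\cdots U_{i_{2j-1}}^{-1}U_{i_{2j}}u,u\rangle\ge c^{2k}/2$$
for all $j\le k$ and all distinct $i_1,\ldots,i_{2j}$ in that set.
\end{lemma}
\begin{proof}
Suppose not. By Ramsey's theorem, for some $j$ and some relative order of $i_1,\ldots,i_{2j}$, there are arbitrarily long sequences in which every tuple with that order violates the inequality. An ultraproduct gives an infinite sequence in which all these coefficients are at most $c^{2k}/2$.

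Let $T$ be the weak operator limit of this sequence along a nonprincipal ultrafilter. Multiplication is separately weakly continuous. Letting the indices tend to infinity one at a time, the largest first, we obtain $\langle(T^*T)^ju,u\rangle\le c^{2k}/2$. But $\langle(T^*T)^ju,u\rangle\ge\|Tu\|^{2j}\ge c^{2k}$.
\end{proof}

The next lemma is a first moment form of the variance inequality for CAT(0) spaces (see \cite{Sturm}).

\begin{lemma}\label{lem:spread}
Let $B_1,\ldots,B_k$ be finite nonempty families of isometries of a proper CAT(0) space, and let $o$ be a point. Let $\gamma_1,\ldots,\gamma_k$ be independent, with $\gamma_j$ equal to the identity with probability $1/2$ and otherwise uniform in $B_j$. Put $a=\E\, d(o,\gamma_k\cdots\gamma_1o)$. Then there are points $p_0,\ldots,p_{k-1}$, equal to $o$ if $a=0$, such that
$$\sum_{j=1}^k\frac1{|B_j|}\sum_{w\in B_j}d(p_{j-1},wp_{j-1})\le26a\sqrt k .$$
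\end{lemma}
\begin{proof}
If $a=0$, all the isometries fix $o$. Assume $a>0$. For a point $x$, let $\psi_x(q)=(d(q,x)^2+a^2)^{1/2}$. Take points $p,q$ at distance $t$, with midpoint $m$, and put $A=\psi_x(p)$, $B=\psi_x(q)$ and $s=d(p,x)+d(q,x)$. Then $|A-B|\le ts/(A+B)$ and $(A+B)^2\ge s^2+4a^2$. The CAT(0) inequality $\psi_x(m)^2\le(A^2+B^2)/2-t^2/4$ therefore gives
\begin{equation}\label{eq:convex}
\frac{A+B}2-\psi_x(m)\ge\frac{t^2-(A-B)^2}{4(A+B)}\ge\frac{a^2t^2}{(A+B)^3}.
\end{equation}

Let $F_j=\E\,\psi_{\gamma_j\cdots\gamma_1o}$, and let $p_j$ be a point where $F_j$ attains its minimum $\rho_j$. Since $F_j(q)=\E F_{j-1}(\gamma_j^{-1}q)$, we have $a=\rho_0\le\cdots\le\rho_k\le2a$.

Write $F_j(q)=\rho_j+\Delta$ and $t=d(p_j,q)$. By \eqref{eq:convex} and Jensen's inequality, $\Delta/2\ge a^2t^2/(4a+\Delta)^3$. We also have $t\le F_j(p_j)+F_j(q)\le4a+\Delta$. Using the first bound when $\Delta\le a$ and the second otherwise, we get $t\le8\sqrt{a\Delta}+5\Delta$.

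Apply this to $F_{j-1}$ at $q=\gamma_j^{-1}p_j$ and take expectations:
$$\E\, d(\gamma_jp_{j-1},p_j)\le8\sqrt{a(\rho_j-\rho_{j-1})}+5(\rho_j-\rho_{j-1}).$$
The right sides sum to at most $13a\sqrt k$. By the triangle inequality, the left side is at least half the average displacement of $p_{j-1}$ under $B_j$.
\end{proof}

Say that matrices in $\GL_m(\C)$ are {\em in general position} if any $m^2$ of them are linearly independent and no two of them generate a virtually solvable group.

\begin{lemma}\label{lem:core}
For every $m\ge2$ there is $k$, and for every $c>0$ there is then $N$, with the following property. If $w_1,\ldots,w_N\in\SL_m(\Qb)$ are in general position, then some measure of norm less than $c$ is supported on products of at most $k+2$ factors $w_i^{\pm1}$ with distinct indices.
\end{lemma}
\begin{proof}
The constants $C,C_1$ below depend only on $m$. Put $R=m^3$, choose an integer $r>4R/c^2$, and let $N=(4k+2)r$. We fix $k$ at the end. Assume that the conclusion fails.

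Let $F$ be a number field containing the entries, and give its places the weights $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. Consider families of norms $p=(\|\cdot\|_v)$, Hermitian on $\C^m$ at the infinite places, ultrametric on $F_v^m$ at the finite ones, and almost all standard. Set
$$\hgt_p(\xi)=\sum_vn_v\log\|\xi\|_v,\qquad s_p(g)=\sum_vn_v\log\|g\|_v$$
for $\xi\in F^m\smallsetminus\{0\}$ and $g\in\SL_m(F)$. We have $1\le\|g^{-1}\|_v\le\|g\|_v^{m-1}$. At each place, the norms up to scaling form a proper CAT(0) space, namely the symmetric space or the building. The displacement of a norm by $g$ lies between $\log\|g\|_v$ and $m\log\|g\|_v$.

Breuillard's height gap theorem \cite{Breuillard} states that there is $\eps_m>0$ such that, for the standard norms,
$$\lim_{j\to\infty}\frac1j\sum_vn_v\log^+\max_{g\in S^j}\|g\|_v\ge\eps_m$$
whenever the finite set $S\subset\GL_m(\Qb)$ generates a group which is not virtually solvable. Changing finitely many norms does not change this limit. Hence $s_p(w_i)+s_p(w_j)\ge\eps_m$ for $i\ne j$ and every $p$. It follows that
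$$\sigma:=\inf_p\ \min_{|J|=2r}\ \max_{i\in J}s_p(w_i)\ge\eps_m/2 .$$
Fix $p$ and $J$ for which the maximum is at most $2\sigma$.

\medskip
{\em Step 1: for any set $J'\subset J$ of size $R$, any $h\in\SL_m(F)$ and any $\xi\ne0$,}
\begin{equation}\label{eq:gain}
\sum_{i\in J'}\big(\hgt_p(hw_i\xi)-\hgt_p(\xi)\big)\ge s_p(h)-C\sigma .
\end{equation}
For a subset $L\subset J'$ of size $m^2$, let $\Delta_L\neq0$ be the determinant of $(w_i)_{i\in L}$ in the space of matrices. It is invariant under conjugation, so Hadamard's inequality bounds it in terms of the operator norms attached to $p$. Put
$$e_v=C\,1_{v\mid\infty}+\sum_{i\in J'}\log\|w_i\|_v+\sum_L\log^+|\Delta_L|_v^{-1}.$$
The product formula and Hadamard's inequality show that $\sum n_ve_v$ is at most a constant times $1+\sigma$, hence a constant times $\sigma$.

At the place $v$, choose an operator $T$ of rank one with $\|hT\xi\|_v=\|h\|_v\|T\|_v\|\xi\|_v$. Expanding $T$ in the basis $(w_i)_{i\in L}$ by Cramer's rule shows that some $i\in L$ satisfies
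$$\log\big(\|hw_i\xi\|_v/\|\xi\|_v\big)\ge\log\|h\|_v-e_v .$$
So this inequality fails for fewer than $m^2$ indices of $J'$. For those indices, the left side is still at least $-(m-1)(\log\|h\|_v+e_v)$. The sum over $J'$ is therefore at least $\log\|h\|_v-Rme_v$. Summing over $v$ gives \eqref{eq:gain}.

\medskip
{\em Step 2: every product $h$ of at most $k$ distinct $w_i$ with $i\notin J$ satisfies $s_p(h)\le C_1\sigma$.}

Renumber so that $J=\{1,\ldots,2r\}$, and let $a_i=w_{r+i}^{-1}hw_i$ for $1\le i\le r$. Suppose that $s_p(h)>C_1\sigma$. The outer factors of $a_i^{\pm1}$ change heights by at most $2m\sigma$. If $C_1$ is big enough, \eqref{eq:gain} applied to $h$ and to $h^{-1}$ thus shows the following: for every $\xi\ne0$, fewer than $R$ indices satisfy $\hgt_p(a_i\xi)\le\hgt_p(\xi)$, and likewise for $a_i^{-1}$.

Fix $\xi_0\ne0$ and put $f(x)=\hgt_p(x\xi_0)$ for $x\in\SL_m(F)$. For unit vectors $u,u'\ge0$, split the sum $\sum_{i,x}u(x)u'(a_ix)$ according to whether $f(a_ix)\le f(x)$ or not. In the first part, each $x$ occurs fewer than $R$ times. In the second, each value of $a_ix$ occurs fewer than $R$ times. By Cauchy--Schwarz, each part is at most $\s\!\!\!\phantom{x}(Rr)^{1/2}$. So $\frac1r\sum\delta_{a_i}$ has norm at most $2\sqrt{R/r}<c$, contrary to our assumption.

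\medskip
{\em Step 3.} Divide the $w_i$ with $i\notin J$ into $k$ blocks of size $4r$. Apply Lemma \ref{lem:spread} at every place, with base point given by $p$, and sum over the places. By Step 2, there are a block and a family of norms $p'$ such that the average of $s_{p'}$ on the block is at most $26mC_1\sigma/\sqrt k$. Choose $k$ so that this is at most $\sigma/4$. Then $2r$ elements of the block satisfy $s_{p'}\le\sigma/2$, which contradicts the definition of $\sigma$.
\end{proof}

\begin{proposition}\label{prop:linear}
For all $d$ and $\eps>0$ there is $\delta>0$ such that every measure on $\GL_d(\C)$ of norm at least $\eps$ gives mass at least $\delta$ to a coset of a triangularizable subgroup. In particular, $\fL$ is good.
\end{proposition}
\begin{proof}
Suppose that $\|\mu\|$ is large and that such cosets have negligible mass. By Lemma \ref{lem:level}, we may assume that every measure on the support of $\mu$ has large norm.

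Among the irreducible subvarieties $V$ of bounded degree which have large mass along a subsequence, choose one of least dimension, and condition $\mu$ on it. By B\'ezout's theorem, $\mu$ is {\em generic} on $V$: a regular function of bounded degree which is not identically zero on $V$ vanishes with negligible probability. By Fubini's theorem, each fixed product measure $\mu^{\otimes j}$ is generic on $V^j$.

The set $H=(V^{-1}V)^{2d^2}$ is a connected algebraic group. The measure $\nu=(\check\mu*\mu)^{*2d^2}$ is generic on $H$ and has large norm. As $V$ lies in a coset of $H$, this group is not triangularizable. Replace $H$ and $\nu$ by their images in a composition factor of $\C^d$ of dimension $m\ge2$. Now $H$ spans the matrix algebra by Burnside's theorem, and it is not solvable by the Lie--Kolchin theorem.

Virtually solvable subgroups of $\GL_m(\C)$ have triangularizable subgroups of bounded index \cite{Wehrfritz}, so they satisfy a common nontrivial law in two variables. This law fails on $H$, which contains a free group.

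Apply Lemma \ref{lem:level} to $\nu$. By genericity, for any fixed $M$ we can choose $g_1,\ldots,g_M$ in the resulting set $\Omega$ so that, among quotients $g_i^{-1}g_j$ formed from disjoint pairs, any $m^2$ are independent and any two violate the law. Take $k$ from Lemma \ref{lem:core}. By Lemma \ref{lem:ramsey}, there is $c>0$ such that for every $N$ we obtain $N$ such quotients $w_i$ with the following property: every measure on the products considered in Lemma \ref{lem:core} has norm at least $c$.

Specialize the entries to $\Qb$, preserving the finitely many nonvanishing conditions. This does not decrease norms. Then rescale the $w_i$ to determinant one, which does not change norms because the scalars form an amenable normal subgroup. The result contradicts Lemma \ref{lem:core}.
\end{proof}

\begin{remark}\label{rem:PGL}
Lifting to $\GL_2$ shows that a measure of large norm on $\PGL_2(\C)$ gives large mass to a coset of the stabilizer of a point of $\PP^1$. The same holds over the algebraic closure of the function field of a complex curve, since that field is isomorphic to $\C$.
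\end{remark}

\subsection{From a measure to a line}

The results of this subsection concern arbitrary isometric actions on real hyperbolic spaces.

\begin{lemma}\label{lem:net}
For every $\tau>0$ there is $M(\tau)$ such that, for every $\HH$ and every measure $\nu$ on $\HH$, a $\tau$-separated subset of $\cF$ in $L^1(\nu)$ has at most $M(\tau)$ elements.
\end{lemma}
\begin{proof}
First consider the functions based in a ball of radius $\rho$ and centre $p$. Use the Hilbert norm obtained by changing the sign of the form on $p^\perp$. The vectors $\bar x=x/(p\cdot x)$ have norm at most $\sqrt2$. So the operator sending a vector $b$ to the function $b\cdot\bar x\in L^2(\nu)$ has Hilbert--Schmidt norm at most $\sqrt2$, and the covering numbers of the image of a ball are bounded independently of $\nu$ and $\HH$. Now $f_{q,\xi}(x)=-(\xi\cdot\bar x)/(q\cdot\bar x)$, where $q$ and $\xi$ have norm at most $\sqrt2e^\rho$ and $q\cdot\bar x\ge e^{-\rho}$. Hence the size of a separated set based in this ball is bounded in terms of $\rho$ and $\tau$.

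Now let $(f_i)$ be any $\tau$-separated set, with base points $q_i$. Choose $R$ so that the right side of \eqref{eq:visual} is at most $\tau/100$ when $d(q,[x,y])\ge R$. Only boundedly many $f_i$ are within $\tau/4$ of a constant. Each of the others satisfies $\iint|f_i(x)-f_i(y)|\,d\nu\,d\nu\ge\tau/4$, so $d(q_i,[x,y])<R$ with probability at least $\tau/10$. Thus one line passes within $R$ of a proportion $\tau/10$ of these $q_i$. Let $t$ be the coordinate of the projection on this line, and $t_i=t(q_i)$.

By the first paragraph, we can keep a fixed proportion of these indices for which the $t_i$ are $2R$-separated. The slabs $|t-t_i|<R$ are then disjoint, so at most $100/\tau$ of them have mass greater than $\tau/100$. The two half-spaces outside such a slab are convex and at distance at least $R$ from $q_i$. So $f_i$ oscillates by at most $\tau/100$ on each.

Therefore all but boundedly many of the retained $f_i$ are within $\tau/10$ of a function $\alpha1_{t<t_i}+\beta1_{t\ge t_i}$ with $|\alpha|,|\beta|\le1$. Two such functions are close when their values of $\alpha$, $\beta$ and $\nu(t<t_i)$ are close. This bounds the number of indices.
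\end{proof}

The proof below uses a barycentre of the kind introduced by Douady and Earle \cite{DE}.

\begin{proposition}\label{prop:line}
For all $\eps,\eta>0$ and every integer $L\ge1$ there is $\delta>0$ with the following property. Let $G$ act by isometries on $\HH$, let $o\in\HH$, and let $\|\mu\|\ge\eps$. Then there are a finite set $D$ with $\mu(D)\ge\delta$ and a point $p\in\HH$, which is a positive linear combination of finitely many points of $Go$, such that the standard generators of $E_L(D^{-1}D)$ move $p$ by at most $\eta$.
\end{proposition}
\begin{proof}
Take $u$ and $\Omega$ from Lemma \ref{lem:level}, and let $\nu$ be the image of the measure $u^2$ under $x\mapsto xo$. For $g\in\Omega$, Cauchy--Schwarz shows that the function $x\mapsto\min(u(x),u(gx))^2$ has sum at least $\frac12(\eps/16)^2$. Let $\theta_g$ be its normalized image in $\HH$. Both $\theta_g$ and $g\theta_g$ are at most $C(\eps)\nu$.

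Put $|\theta|_\cF=\sup_{f\in\cF}|\int f\,d\theta|$. This seminorm is $G$-invariant. Let $\tau>0$, to be chosen later. Take a sufficiently fine net of $\cF$ in $L^1(\nu)$, and sort the elements of $\Omega$ by the approximate integrals of its members against $\theta_g$ and $g\theta_g$. By Lemma \ref{lem:net}, we obtain $D_0\subset\Omega$, of mass bounded below in terms of $\eps$ and $\tau$, such that
$$|\theta_g-\theta_h|_\cF\le\tau,\qquad|g\theta_g-h\theta_h|_\cF\le\tau\qquad(g,h\in D_0).$$
Fix $g_0\in D_0$, and put $\theta=\theta_{g_0}$ and $S_0=g_0^{-1}D_0$. Then $|s\theta-\theta|_\cF\le2\tau$ for $s\in S_0$.

Minimize $\int\log(q\cdot x)\,d\theta(x)$ over the finite dimensional hyperbolic subspace spanned by the support of $\theta$. At the minimum $p$ we have $\int x^p\,d\theta=0$. Thus $p=\int x/(p\cdot x)\,d\theta$ is a positive combination of points of $Go$.

Let $L'=4L+10$, and let $Q_j$ be the set of images of $p$ under words of length at most $j$ in $S_0^{\pm1}$. A function based at $wp$ has integral zero against $w\theta$, so
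\begin{equation}\label{eq:flat}
\Big|\int f\,d\theta\Big|\le2L'\tau\quad\text{for all }f\in\cF\text{ based at a point of }Q_{L'} .
\end{equation}

We claim that, given $\beta>0$, the set $Q_{L'}$ lies within $\beta$ of a line if $\tau$ is small enough in terms of $\beta$ and $L$. We may assume that its diameter $T$ exceeds $\beta$. Take the line through a diametral pair, with coordinates $0$ and $T$. By \eqref{eq:flat}, the positive function $\tanh t(x)-\tanh(t(x)-T)$ has integral at most $4L'\tau$. On the slab $-R\le t\le T+R$, it is at least $\beta\cosh^{-2}(R+\beta)$. So for fixed $R$, the mass $\kappa$ of this slab tends to zero with $\tau$.

Suppose that $q\in Q_{L'}$ is at distance $\rho>\beta$ from the line. Its projection $q^*$ has coordinate in $[0,T]$, by the maximality of $T$. Let $t'$ be the coordinate on the perpendicular line from $q^*$ to $q$, with $t'(q^*)=0$. Since $|x^{q^*}|<1$,
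$$\tanh^2(t(x)-t(q^*))+\tanh^2t'(x)\le1 .$$
For a suitable $R=R(\beta)$, this gives $|t'|\le\beta/2$ outside the slab. Hence
$$\int\tanh(\rho-t')\,d\theta\ge(1-\kappa)\tanh(\beta/2)-\kappa .$$
For small $\tau$ this contradicts \eqref{eq:flat} at $q$, and the claim follows.

On $Q_{L'}$, distances agree with differences of the coordinate $t$ up to $2\beta$. So for each $s\in S_0$ there is an isometry $\iota_s$ of $\mathbb R$ such that
$$t(sq)=\iota_s(t(q))+O(\beta)\qquad(q\in Q_{L'-1}),$$
as one sees by comparing distances to the two points where $t$ is extreme. The corresponding formula for $s^{-1}$ and $\iota_s^{-1}$ holds on $Q_{L'-2}$.

Choose $D\subset D_0$ of at least half the mass such that the isometries $\iota_{g_0^{-1}g}$, $g\in D$, all have the same orientation. Each element of $D^{-1}D$ is then a word $s^{-1}s'$ for which $\iota_s^{-1}\iota_{s'}$ is a translation. A standard generator of $E_L(D^{-1}D)$ is thus a word of length at most $4L+8$ whose associated isometry of $\mathbb R$ is trivial. It moves $p$ by $O(L\beta)$, which is at most $\eta$ for small $\beta$.
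\end{proof}

\subsection{Transformations of small displacement}

We next prove a Margulis lemma for $\Cr$. For a single element, a statement of this kind follows from the gap theorem of Blanc and Cantat \cite{BC}. The computation refines Noether's inequality, and the two kinds of cusp which appear are those of Lonjou's Vorono\"{\i} cells \cite{Lonjou}.

\begin{proposition}\label{prop:margulis}
There is $\eta>0$ with the following property. If a point $p$ of the hyperbolic space is a positive combination of finitely many points of $\Cr\cdot\ell$, then the elements of $\Cr$ which move $p$ by at most $\eta$ generate a group without loxodromic elements.
\end{proposition}
\begin{proof}
We prove this for all isometries of the lattice preserving the hyperbolic space, and for positive combinations of points of $W\ell$. We may then replace $p$ by any point of $Wp$. Choose one, $p=d\ell-\sum a_ie_i$, with $d$ minimal and $a_1\ge a_2\ge\cdots$. The minimum exists because $d$ is a fixed positive combination of positive integers. By (C1) and minimality,
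$$a_i\ge0,\qquad\omega:=3d-\sum a_i\ge0,\qquad r:=d-a_1-a_2-a_3\ge0 .$$
If $s$ moves $p$ by at most $\eta$, then $(sz)\cdot p\le e^\eta\,z\cdot p$ for all $z$ in the closed positive cone. Suppose that there is a sequence of counterexamples with $\eta\to0$.

\medskip
Case 1) The degree $d$ is bounded by some $d_0$. Let $U$ be the set of lattice points of the hyperbolic space. If $z\in U$ and $z\cdot p\le d_0+1$, then $z\cdot\ell$ is bounded. So $z$ has boundedly many nonzero coordinates, all of them bounded.

Since $a_i\le3d_0/i$, we may assume that $(d,a_1,a_2,\ldots)$ converges uniformly. The limit coordinates, together with $0$, form a countable compact set. So do their integer combinations of bounded length with bounded coefficients. Hence there is a fixed interval $[t,t']\subset(d_0,d_0+1)$, with $t<t'$, which eventually contains no value $z\cdot p$ with $z\in U$.

Once $e^\eta t<t'$, the nonempty bounded set $\{z\in U: z\cdot p\le t\}$ is invariant under the group in question. This group therefore has no loxodromic element.

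\medskip
Case 2) The degree $d$ tends to infinity. Expanding $p^2=1$ gives
$$1=2(a_1a_2-a_3^2)+r(d+a_1+a_2-2a_3)+a_3\omega+\sum_{i\ge4}a_i(a_3-a_i),$$
and every term is nonnegative. Thus $r\to0$, $a_1\to\infty$ and $a_2(a_1-a_3)\le1/2$.

If $a_3\le a_1/2$, then $a_2\to0$, and $z=\ell-e_1$ satisfies $z\cdot p=r+a_2+a_3\to0$.

If $a_3>a_1/2$, then $a_1-a_3$, $\omega$ and $\sum_{i\ge4}\min(a_i,a_3-a_i)$ all tend to zero. Let $j$ be the number of indices with $a_i>a_3/2$. Then $\sum a_i=ja_3+o(1)$, while $3d-\omega=9a_3+o(1)$. So $j=9$, and $z=3\ell-e_1-\cdots-e_9$ satisfies $z\cdot p=\omega+\sum_{i>9}a_i\to0$.

In both situations, $z$ is a primitive isotropic vector. If $s$ moves $p$ by at most $\eta$, the nonnegative integer $z\cdot sz$ is at most $2(z\cdot p)(sz\cdot p)$, so it eventually vanishes. Hence $sz=z$. No loxodromic isometry fixes a nonzero isotropic vector, and we again have a contradiction.
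\end{proof}

\subsection{Chains of commutator subgroups}

\begin{proposition}\label{prop:chain}
There is $m_0$ such that the following hold for every finite symmetric set $S\subset\Cr$ containing $1$.
\begin{enumerate}
\item If $E_{m_0}(S)$ is bounded, then $\langle S\rangle\in\fL$.
\item If $E_{m_0+1}(S)$ has no loxodromic element, then $\langle S\rangle$ belongs to $\fL$ or is conjugate into $\cJ$.
\end{enumerate}
\end{proposition}
\begin{proof}
With $I$ as in (C4), put $e=I!$, $T=Ie^2$ and $m_0=9(T+3)$. Write $E_m=E_m(S)$.

(1) For $m\le m_0$, let $G_m$ be the Zariski closure of $E_m$.

Suppose first that $\dim G_{m_0-1}>8$. By (C3) we may assume that $G_{m_0}^\circ\subset\Aut^\circ(\mathbb F_n)$, with $n\ge1$. Let $H$ be any closed subgroup of the latter group of dimension greater than $8$. It preserves only one fibration, since two would give a homomorphism to $\PGL_2\times\PGL_2$ with finite kernel. It contains a nontrivial map $(x,y)\mapsto(x,y+P(x))$, since these maps form a subgroup of codimension $4$. So it preserves only one section of that fibration, the negative one.

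This applies to $G_{m_0-1}^\circ$ and to its conjugates by elements of $S$. Hence $S$ preserves the fibration and the section. Then $\langle S\rangle$ acts on the base with solvable kernel, and it belongs to $\fL$.

Otherwise, there is $m_1$ such that $G_m^\circ$ equals a fixed group $H$ of dimension at most $8$ for $m_1\le m\le m_1+T+2$. Then $S$ normalizes $H$. Consider the finite subgroups $\Phi_m=G_m/H$ of $\Lambda=\langle S\rangle H/H$. Let $A_m\subset\Phi_m$ be generated by the $e$-th powers. By (C4), it is abelian, is generated by two elements, and has index at most $T$.

Put $t=m_1+T$. For $j=0,1,2$, let $Q_j$ be generated by the conjugates of $A_t$ under $S^j$, so that $Q_j\subset A_{t+j}$. We claim that $Q_1=Q_2$. It is enough to compare the Sylow $p$-subgroups, for which we keep the same names and use additive notation. Write $Q_1\cong\Z/p^a\times\Z/p^b$ with $a\le b$.
\begin{itemize}
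\item The group $p^aQ_1$ is cyclic, so its subgroup $p^aQ_0$ equals its conjugates under $S$. Hence $p^aQ_2=p^aQ_1=p^aQ_0$.
\item The kernel of multiplication by $p^a$ has order $p^{2a}$ in $Q_1$, and order at most $p^{2a}$ in $Q_2$.
\end{itemize}
Thus $|Q_1|=|Q_2|$, which proves the claim.

It follows that $Q_1$ is a finite normal subgroup of $\Lambda$. The images of $\Phi_{m_1}\subset\cdots\subset\Phi_t$ in $\Lambda/Q_1$ have order at most $T$, so two consecutive ones coincide. Their common image is normal and contains the commutators of the generators. Hence $\Lambda$ is finite-by-abelian.

Now let $\langle S\rangle$ act on the Lie algebra of $H/{\rm Rad}(H)$, which has dimension at most $8$. The kernel meets $H$ in a solvable group, and its quotient by this intersection embeds in $\Lambda$. So the kernel is amenable, and $\langle S\rangle\in\fL$.

(2) By (1), we may assume that $E_{m_0}$ is unbounded. By (C2), the group $E_{m_0+1}$ preserves a fibration of genus $0$ or $1$. This is the only fibration preserved by $E_{m_0}$, and also the only one preserved by $sE_{m_0}s^{-1}$ for $s\in S$. So $S$ preserves it.
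\end{proof}

\subsection{The de Jonqui\`eres case}

We first isolate the analytic part of the argument. Until the end of Lemma \ref{lem:abelian}, $K$ may be the function field of any complex curve. We put $\cN=\PGL_2(K)$ and $G=\cN\rtimes B$, where $B$ is a solvable group of automorphisms of the curve. The following subgroups of $G$ are solvable, because they meet $\cN$ in solvable groups:
\begin{itemize}
\item the centralizer $C(y)$ of an element $y\in\cN\smallsetminus\{1\}$;
\item the stabilizer of a closed point of $\PP^1_K$ of degree at most $2$.
\end{itemize}

Consider a sequence of symmetric measures $\mu$ on $G$ such that
\begin{equation}\label{eq:hyp}
\|\mu\|\text{ is large, and cosets of solvable subgroups have negligible mass.}
\end{equation}
The operator $\lambda(\mu)$ is self-adjoint with nonnegative entries. So there are unit vectors $u\ge0$ such that $\|\lambda(\mu)u-\|\mu\|u\|$ is negligible. Put $\varphi(x)=\langle\lambda(x)u,u\rangle\in[0,1]$.

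\begin{definition}
A random element $X$ of $G$ is {\em recurrent} if $\E\varphi(X)$ is large.
\end{definition}

The law of a recurrent element has large norm. In what follows, $X'$ and $X''$ denote independent copies of $X$, and $g$ denotes an element of law $\mu$ independent of the other variables in the expression. Note that $g$ is recurrent.

\begin{lemma}\label{lem:rec}
If $X$ is recurrent, then so are $gX^{-1}X'g^{-1}$ and $X''X^{-1}X'X''^{-1}$.
\end{lemma}
\begin{proof}
Put $T_X=\E\lambda(X)$. For $Y$ independent of $X,X'$, we have
$$\E\varphi(YX^{-1}X'Y^{-1})=\E\|T_X\lambda(Y)^{-1}u\|^2\ge\|T_XT_Y^*u\|^2 .$$
For $Y=g$, the last norm is at least $\|\mu\|\,\E\varphi(X)$, up to a negligible error. For $Y=X''$, it is at least $\|T_X^*u\|^2\ge(\E\varphi(X))^2$.
\end{proof}

\begin{lemma}\label{lem:double}
Let $M$ be a normal subgroup of $G$, and let $Y$ be a random element whose image in $G/M$ has negligible atoms. Suppose that $gYg^{-1}$ lies in a left coset of a subgroup $H$ with large probability. Then there are values $y_1,y_2$ of $Y$ such that $y=y_1^{-1}y_2\notin M$ and $gyg^{-1}\in H$ with large probability.
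\end{lemma}
\begin{proof}
By Cauchy--Schwarz, with large probability both $gYg^{-1}$ and $gY'g^{-1}$, formed with the same $g$, lie in the coset. The event $Y^{-1}Y'\in M$ is negligible. Now fix the values of $Y$ and $Y'$.
\end{proof}

\begin{lemma}\label{lem:atom}
Assume \eqref{eq:hyp}, and let $X$ be recurrent.
\begin{enumerate}
\item If $X$ takes its values in one coset of $\cN$, then it has a large atom.
\item If $X$ takes its values in $\cN\rtimes A$ with $A\subset B$ abelian, there is a constant $c>0$ with the following property. For a set of values $w$ of $X^{-1}X'$ of probability at least $c$, some left coset $D_w$ of $C(w)$ contains $X$ with probability at least $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise, along a subsequence, $Y=X^{-1}X'\in\cN$ has negligible atoms. The element $gYg^{-1}\in\cN$ is recurrent. By Remark \ref{rem:PGL}, it lies with large probability in a coset of the stabilizer of a point $b\in\PP^1(\overline K)$. Lemma \ref{lem:double} gives $y\in\cN\smallsetminus\{1\}$ such that $gyg^{-1}$ fixes $b$ with large probability.

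A nontrivial element of $\cN$ has at most two fixed points. So $b$ has degree at most $2$ over $K$, and these $g^{-1}$ send the closed point defined by $b$ to one of at most two closed points determined by $y$. Hence these $g$ lie in at most two cosets of solvable subgroups, contrary to \eqref{eq:hyp}.

(2) By Lemma \ref{lem:rec}, there is a set of values $w$ of large probability for which $\E\varphi(XwX^{-1})$ is uniformly large. The element $XwX^{-1}$ takes its values in $w\cN$. Apply (1) to the value $w$ for which its greatest atom is smallest. This gives uniformly large atoms for all these $w$. The fibres of $x\mapsto xwx^{-1}$ are the left cosets of $C(w)$.
\end{proof}

\begin{lemma}\label{lem:abelian}
If $B$ is abelian, then $G$ is good. In particular, $\cT$ and $\cD$ are good.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:reduce}, it suffices to rule out \eqref{eq:hyp}. Let $\nu=\mu*\mu$. Lemma \ref{lem:atom}(2) gives a set $V$ with $\nu(V)\ge c$ and cosets $D_w$ with $\mu(D_w)\ge c$ for $w\in V$. If $w,w'\in V$ do not commute, then $[w,w']\in\cN\smallsetminus\{1\}$, and $D_w\cap D_{w'}$ lies in a coset of the solvable group $C([w,w'])$. So these intersections have negligible mass.

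We now use dependent random choice. Put $V_g=\{w\in V:g\in D_w\}$. The expectation of $\nu(V_g)^2$ is at least $c^4$, while the expected mass of the noncommuting pairs in $V_g$ is negligible. So for some $g$, the set $V_g$ has large mass and at most one percent of its pairs, measured by $\nu\otimes\nu$, fail to commute.

Let $V'$ consist of the elements of $V_g$ which commute with at least nine tenths of $V_g$. Then $\nu(V')\ge\frac9{10}\nu(V_g)$. Either $V'$ generates an abelian group, or two of its elements have a nontrivial commutator. In the second case this commutator lies in $\cN$ and commutes with at least eight tenths of $V_g$. In both cases $\nu$ gives large mass to a solvable subgroup, so $\mu$ gives large mass to one of its cosets.
\end{proof}

We return to $K=\C(x)$. For $v\in\PP^1(\C)$, let $T_v$ be the vertex set of the Bruhat--Tits tree at $v$. It consists of the homothety classes of lattices in $K^2$ over the local ring at $v$. Let $o_v$ be the standard vertex.

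\begin{lemma}\label{lem:poly}
The group $\cP$ is good.
\end{lemma}
\begin{proof}
The group $\cP$ acts on the tree at $\infty$. The affine maps of $x$ fix $o_\infty$, and a matrix $M\in\GL_2(\C[x])$ moves it by $2\deg M$. So a subgroup of $\cP$ fixing a point of this tree is bounded.

By Burger, Iozzi and Monod \cite{BIM}, every tree has an equivariant map $\Psi$ from its vertices to a real hyperbolic space with $\cosh d(\Psi x,\Psi y)=e^{d(x,y)}$. A tree automorphism without a fixed point then moves every point of the hyperbolic space by at least $1$.

Apply Proposition \ref{prop:line} to this action, with $\eta=1/3$ and $L=m_0$, and put $S=D^{-1}D$. The standard generators of $E_{m_0}(S)$ and their pairwise products all have fixed points in the tree. By Serre's lemma \cite{Trees}, they have a common fixed point. Hence $\langle S\rangle\in\fL$ by Proposition \ref{prop:chain}(1), and Lemma \ref{lem:reduce} applies.
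\end{proof}

The last lemma uses the action on the product of the trees at the finite places, which also appears in \cite{LPU}.

\begin{lemma}\label{lem:transport}
Let $y,z\in\cT\smallsetminus\cN$. The set of $h\in\cB$ such that $hyh^{-1}$ commutes with $z$ lies in one coset of a conjugate of $\cP$, or in two cosets of $\cT$.
\end{lemma}
\begin{proof}
An element $h\in\cB$ maps $T_v$ bijectively to $T_{\bar hv}$, and sends $o_v$ to $o_{\bar hv}$ for all but finitely many $v$. So $\cB$ acts on $\prod_{v\in\C}T_v$. Since $\C[x]$ is a principal ideal domain, the families which are standard at all but finitely many places form one orbit, and the stabilizer of $(o_v)$ is $\cP$.

Let $\bar y$ be the translation by $t\ne0$. For each sign, there is a unique family $m^\pm(y)$ which is fixed by $y$ and which, for every $v$, is standard at $v\pm kt$ for all sufficiently great $k$. Its component at $v$ is the eventual value of $y^{\mp k}o_{v\pm kt}$. By uniqueness,
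$$m^\pm(hyh^{-1})=h\,m^\pm(y)\qquad(h\in\cB).$$
The set $\Sigma(y)$ of places where $m^+(y)$ and $m^-(y)$ differ is a finite union of cosets of $\Z t$.

Suppose that $y'=hyh^{-1}$ commutes with $z$. Then $z$ fixes both families $m^\pm(y')$.

\medskip
Case 1) The set $\Sigma(y)$ is empty. Then $m^+(y)$ and $m^+(y')$ are standard at all but finitely many places. Being fixed by $z$, the second family equals $m^+(z)$. So $h\,m^+(y)=m^+(z)$, which confines $h$ to one coset of a conjugate of $\cP$.

\medskip
Case 2) The set $\Sigma(y)$ is not empty. Since $\bar z$ preserves $\Sigma(y')$, the translation $\bar z$ is a rational multiple of $\bar y'$. The families $m^\pm(y')$ then have the properties which characterize $m^\pm(z)$, in one order or the other. Hence $\bar h\Sigma(y)=\Sigma(y')=\Sigma(z)$. The translations preserving $\Sigma(y)$ form an infinite cyclic group, and the linear part of $\bar h$ maps it onto the corresponding group for $\Sigma(z)$. This determines the linear part up to sign.
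\end{proof}

\begin{proposition}\label{prop:jonq}
The group $\cJ$ is good.
\end{proposition}
\begin{proof}
By Remark \ref{rem:PGL}, applied to the action on the base, and Lemma \ref{lem:reduce}, it suffices to show that $\cB$ is good. Suppose that it is not. By Lemmas \ref{lem:reduce}, \ref{lem:abelian} and \ref{lem:poly}, there is a sequence of symmetric measures satisfying \eqref{eq:hyp} for which the cosets of conjugates of $\cT$, $\cD$ and $\cP$ also have negligible mass. In particular, the linear part of $\bar g$ has negligible atoms, and so does $\bar g(x_0)$, uniformly in $x_0\in\C$.

Apply Lemma \ref{lem:rec} to an element of law $\mu$ and fix the middle factor. We obtain $w\notin\cT$ such that $X=gwg^{-1}$ is recurrent. The map $\bar X$ is a homothety of fixed ratio. Its centre is the image under $\bar g$ of the centre of $\bar w$, so $\bar X$ has negligible atoms. Therefore $Y=X^{-1}X'$ lies in $\cT$ and has negligible atoms modulo $\cN$.

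With a new independent $g$, the same is true of $Z=gYg^{-1}$, and $Z$ is recurrent by Lemma \ref{lem:rec}. Lemma \ref{lem:atom}(2) now gives $z\in\cT\smallsetminus\cN$ such that $Z$ lies in a coset of $C(z)$ with large probability. By Lemma \ref{lem:double}, there is $y\in\cT\smallsetminus\cN$ such that $gyg^{-1}$ commutes with $z$ with large probability. But by Lemma \ref{lem:transport}, this event is negligible.
\end{proof}

\end{document}
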